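# Homogeneous Spaces, Tensor Products, and Fast Fourier Transforms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that on every $n$-dimensional homogeneous space of a compact connected Lie group, a function of bandlimit $b$ can be expanded into harmonics, and recovered from its expansion, exactly in $O(b^n\log^C b)$ arithmetic operations. This extends the quasi-linear bound of Driscoll and Healy from the sphere to all compact homogeneous spaces, with arbitrary multiplicities. The proof uses a residue functional on a flag variety and bases with fast conversion in arbitrary multigraded domains. As an application, we obtain a quasi-linear Clebsch–Gordan transform for every semisimple group.

## 1. Introduction

Expansions in spherical harmonics, and their analogs on other compact homogeneous spaces, are a basic tool of computational harmonic analysis. Let $X=K/K_0$ be a homogeneous space of dimension $n$ of a compact connected Lie group $K$. A function on $X$ has *bandlimit* $b$ if it involves only representations whose highest weights have size at most $b$. Such functions form a space of dimension of order $b^n$, so passing from samples to harmonics by a dense matrix takes about $b^{2n}$ operations.

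The model result is the algorithm of Driscoll and Healy [6], which does this exactly on the two-sphere in $O(b^2\log^2 b)$ operations. It leads to two questions.

First, does every compact homogeneous space have a quasi-linear transform? When the harmonics factor into orthogonal polynomials in one variable, as on spheres, one can use the fast polynomial transforms of [7]. In higher rank, the closest earlier work is that of Maslen [13], see also [14]. He separates variables in Gelfand–Tsetlin bases and treats the classical groups as well as homogeneous spaces. The bounds obtained for the classical groups exceed the number of coefficients by a power of $b$ that grows with the rank. More recently, butterfly compression was used for approximate harmonic transforms on manifolds [2]. Schmidhuber and Harrow [15] constructed approximate *quantum* Fourier transforms on all compact Lie groups and also considered homogeneous spaces. Neither work gives an exact classical algorithm. To our knowledge, the question has remained open even for Grassmannians and flag manifolds of higher rank.

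Second, can a tensor product of two large irreducible representations be decomposed in quasi-linear time? For $\mathrm{SU}(2)$, the Clebsch–Gordan coefficients are Hahn polynomials [12], so [7] applies again; see [17] for recent work on fast tensor products for the rotation group. In higher rank, there are algorithms producing the table of coefficients, for instance [1], but the table is much larger than the tensor product itself.

We answer both questions positively. Complexity is measured by linear circuits over $\mathbf C$: arithmetic is exact, and constants independent of the input are precomputed. The main result is the following, see Theorem 5.1 and Section 5.5.

**Theorem A.** *The $K$-finite functions on $X$ have a basis adapted to a decomposition into irreducible representations with the following property. The coefficients of a function of bandlimit $b$ can be computed from $O(b^n)$ samples, and the samples from the coefficients, in $O(b^n\log^C b)$ operations. The constants depend only on $K$ and $K_0$.*

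This is optimal up to the logarithmic factor. The proof has three ingredients.

First, we use the Borel–Weil realization of representations as sections of line bundles on a flag variety. The $K_0$-fixed vectors are then combinations of products of large powers of finitely many sections. A derivative of such a product, divided by the product, depends *polynomially* on the exponents. This allows a recursion by evaluation and interpolation, in the spirit of van der Hoeven's multiplication of differential operators [10].

Second, we represent the dual vectors in the same form, using negative powers and a residue functional that admits integration by parts. For compact symmetric spaces of rank one, negative powers of the Poisson kernel appear as dual kernels in Sherman's work [16].

Third, we need bases in the representations and in the multiplicity spaces. They come from a general statement, see Theorem 4.1.

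**Theorem B.** *Let $A$ be a finitely generated positively multigraded domain whose field of degree-zero fractions has transcendence degree $c$. Then $A$ has a homogeneous basis in which elements of degree $O(b)$ can be expanded, and from which they can be reassembled, in $O(b^c\log^C b)$ operations.*

The basis is constructed recursively by the order of vanishing along a divisor. Schmidhuber and Harrow use such a splitting on flag manifolds in their quantum construction [15, Section 8.1].

Finally, we combine the transforms on two homogeneous spaces to decompose tensor products, see Theorem 6.2.

**Theorem C.** *Let $G$ be a simply connected complex semisimple group with $N$ positive roots. Its irreducible representations $V_\lambda$ have bases such that, for all $\lambda,\mu$ of size at most $b$, an isomorphism of $G$-modules*
$$V_\lambda\otimes V_\mu\xrightarrow{\ \sim\ }\bigoplus_\nu V_\nu^{\oplus m_{\lambda\mu}^\nu}$$
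*and its inverse can be applied in $O(b^{2N}\log^C b)$ operations.*

When all Dynkin labels of $\lambda$ and $\mu$ are comparable to $b$, the tensor product has dimension of order $b^{2N}$.

Our bases are in general not orthonormal. We make no claim about numerical stability or the cost of precomputation.

**Structure of the paper.** Section 2 collects facts about linear circuits. Section 3 treats computations in function fields and with jets. Theorem B is proved in Section 4, Theorem A in Section 5, and Theorem C in Section 6.

## 2. Background: linear circuits

### 2.1. General setup

A gate of a linear circuit forms a linear combination of two earlier values with constant coefficients. The *cost* of a linear map between coordinate spaces is the least total number of inputs, gates and outputs of a circuit computing it. A map defined on a subspace may be extended linearly in any way.

Groups, varieties, algebras and their generators are *fixed*, while $b\geq2$ varies. An object is *known* if it does not depend on the input of the circuit. We write $\tilde O(w)$ for $O(w\log^C b)$, where the constants depend only on fixed data. All degrees below are $O(b)$.

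We use two standard facts, see [5, Chapters 2, 3 and 13] and [8, Chapters 8–10].

* **Transposition.** A matrix and its transpose have the same cost up to a constant factor.
* **Polynomial arithmetic.** Consider polynomials in a fixed number of variables with partial degrees $O(d_1),\dots,O(d_k)$, where $d_i\ge1$. Multiplication by a known polynomial of this kind, translation of the variables, and evaluation and interpolation on a product grid of comparable size cost $\tilde O(d_1\cdots d_k)$.

The same bound holds for exact division by a known polynomial, by evaluation on a grid avoiding its zeros. For a known linear form $\mathcal L$, it also holds for the *Hankel map*
$$P\longmapsto\big(\mathcal L(y^aP)\big)_a,\qquad a_i=O(d_i),\tag{2.1}$$
since this is a convolution with a known array.

### 2.2. Triangular systems

The next lemma is the usual recursion behind relaxed computation [11].

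**Lemma 2.1.** *Let $S$ be a block lower triangular matrix with $m$ block rows and block columns. Assume that each diagonal block has a left inverse of cost at most $w$, and that the submatrix on any $k$ consecutive block indices has cost at most $kw$. Then $S$ has a left inverse of cost $O(mw\log 2m)$.*

*Proof.* Recover the first half of the unknown blocks recursively, subtract their contribution, and recover the second half. The cost for $k$ blocks satisfies $T(k)\le T(\lceil k/2\rceil)+T(\lfloor k/2\rfloor)+O(kw)$. ∎

## 3. Function fields

### 3.1. General definitions and properties

Let $\mathcal K$ be a finitely generated field over $\mathbf C$ of transcendence degree $c$.

**Definition 3.1.** A *model* of $\mathcal K$ is a subring
$$\mathcal B=\bigoplus_j\eta_j\,\mathbf C[t_1,\dots,t_c,p^{-1}],$$
where $t$ is a transcendence basis, $(\eta_j)$ is a basis of $\mathcal K$ over $\mathbf C(t)$, and $0\ne p\in\mathbf C[t]$. An element has *height* at most $e$ if it equals $p^{-e}\sum_j\eta_jP_j(t)$ with $\deg P_j\le e(1+\deg p)$. We encode it by the $O(e^c)$ coefficients of the $P_j$.

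After replacing $p$ by a multiple, a model contains any prescribed finite subset of $\mathcal K$. We make such enlargements without comment. The height of a product is at most the sum of the heights plus a constant. On elements of height $O(e)$, multiplication by a known element of height $O(e)$ costs $\tilde O(e^c)$. Changing $p$ or the height bound has the same cost, by multiplication or exact division.

A *dyadic cube* of side $s$ is a set $Q=a_Q+\{0,\dots,s-1\}^m$, where $s$ is a power of two and $a_Q\in s\mathbf N^m$. Its *children* are the dyadic cubes of side $s/2$ contained in it. The following lemma is a multivariate form of divide-and-conquer composition, compare [3].

**Lemma 3.2.** *Fix $\theta_1,\dots,\theta_m\in\mathcal K^\times$. Let $S\subset\{0,\dots,e\}^m$ lie in an affine subspace of dimension at most $c$. Then the map $(x_a)\mapsto\sum_{a\in S}x_a\theta^a$ costs $\tilde O(e^c)$.*

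*Proof.* For a dyadic cube $Q$ of side $s=O(e)$, set
$$F_Q=\sum_{a\in S\cap Q}x_a\theta^{a-a_Q}.$$
This element has height $O(s)$, and
$$F_Q=\sum_{Q'\text{ child of }Q}\theta^{a_{Q'}-a_Q}F_{Q'}.\tag{3.1}$$
One application of (3.1) costs $\tilde O(s^c)$, and $O((e/s)^c)$ cubes of side $s$ meet $S$. There are $O(\log 2e)$ values of $s$. ∎

Applying the lemma to the variables of one model, viewed as elements of another, we see that changing the model costs $\tilde O(e^c)$ on elements of height $O(e)$.

Let $\operatorname{val}$ be a *divisorial* valuation of $\mathcal K$: it is discrete and trivial on $\mathbf C$, and its residue field $\mathcal K'$ is finitely generated of transcendence degree $c-1$. Choose a uniformizer $\tau$ and units $t_2,\dots,t_c$ with algebraically independent residues. The completion of $\mathcal K$ is $\mathcal K'((\tau))$, with a coefficient field containing $t_2,\dots,t_c$. We use a model of $\mathcal K'$ in these variables.

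For fixed $z\in\mathcal K$, the coefficient of $\tau^j$ in $z$ has height $O(|j|+1)$. This is Eisenstein's argument. Since $z$ is a simple root of a polynomial over $\mathcal K'[\tau]$, removing a long initial segment and dividing by a power of $\tau$ gives a series satisfying $z'=\tau\Pi(\tau,z')$, with $\Pi$ a polynomial over $\mathcal K'$. The $j$-th coefficient of $z'$ is a polynomial of degree at most $j$ in the coefficients of $\Pi$.

Consequently, if a monomial in fixed elements has exponents $O(e)$, then its expansion begins in order $O(e)$, and its coefficients up to order $O(e)$ have height $O(e)$.

**Lemma 3.3.**

1. *Expanding an element of height $O(e)$ up to order $O(e)$ in $\tau$ costs $\tilde O(e^c)$.*
2. *Fix $\theta_1,\dots,\theta_m\in\mathcal K^\times$, and let $1\le k\le e$. Suppose that $S\subset\{0,\dots,e\}^m$ meets*
$$O\big((1+k/s)(e/s)^{c-1}\big)\tag{3.2}$$
*dyadic cubes of each side $s\le2e$, and that $\operatorname{val}\theta^a\ge d$ for $a\in S$. Then computing $\sum_{a\in S}x_a\theta^a$ modulo $\tau^{d+k}$ costs $\tilde O(ke^{c-1})$.*

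*Proof.* For (1), pass to a model in the variables $\tau,t_2,\dots,t_c$, with height bound $e'=O(e)$. Then multiply each $P_j$ by the known series $\eta_jp^{-e'}$.

For (2), use (3.1) in $\mathcal K$ until the side is comparable to $k$, and expand the resulting elements by (1). By (3.2), this costs $\tilde O(ke^{c-1})$.

For larger cubes, retain only the $k$ coefficients of $F_Q$ beginning in order $d-\operatorname{val}\theta^{a_Q}$. The earlier coefficients vanish. If $Q$ meets $S$, this starting order is at most $O(s)$, so the retained coefficients have height $O(s)$. Formula (3.1) determines them from those of the children, using the first $k$ terms of each multiplier. This costs $\tilde O(ks^{c-1})$ for each of the $O((e/s)^{c-1})$ cubes of side $s$. ∎

### 3.2. Technical lemmas

Let $x_0$ be a smooth point of a variety of dimension $n\ge1$. A *chart* at $x_0$ is a rational map from $\mathbf A^n$ that is defined and étale at $0$ and sends $0$ to $x_0$. It identifies the completed local ring with $\mathbf C[[x_1,\dots,x_n]]$. Let $\mathfrak m$ be the maximal ideal; its non-positive powers denote the whole ring. The quotient $\mathfrak m^d/\mathfrak m^{d+k}$ is a *window* of width $k$, encoded by Taylor coefficients.

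**Lemma 3.4.** *On $\mathfrak m^d/\mathfrak m^{d+k}$, multiplication by a known series and the transition between two fixed charts cost $\tilde O(k(d+k)^{n-1})$.*

*Proof.* Put $\tau=x_1$ and $t_i=x_i/x_1$. In these variables, the first assertion is polynomial multiplication.

For the second, fix regular local parameters $z_1,\dots,z_n$ at $x_0$. In a chart they become rational functions $\theta_i(x)$. The passage from Taylor coefficients in $z$ to those in $x$ is the sum of the monomials $\theta^a$ over $d\le|a|<d+k$. This set satisfies (3.2) with $e=d+k$ and $c=n$. So Lemma 3.3, applied to the order of vanishing at $0$, gives the bound.

This map is block triangular by degree. Its diagonal blocks are linear substitutions in homogeneous polynomials, whose inverses are covered by the same argument with $k=1$. Lemma 2.1 gives the bound for the inverse. Now pass from one chart to the other through the parameters $z$. ∎

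**Lemma 3.5.** *Fix a chart at $x_0$ and the vector field $\xi$ of an algebraic action of the additive group, with $\xi(x_0)\ne0$. For any known series $w$, the operator*
$$(\xi+w)^s\colon\ \mathfrak m^d/\mathfrak m^{d+k}\longrightarrow\mathfrak m^{d-s}/\mathfrak m^{d+k-s}$$
*costs $\tilde O(k(d+k)^{n-1})$, uniformly in $w$ and $s$.*

*Proof.* Apply the flow of $\xi$ to a coordinate hyperplane transversal to it. This gives a fixed chart in which $\xi=\partial_1$. Solve $\partial_1h=wh$ with $h(0)=1$. Then $(\xi+w)^s=h^{-1}\partial_1^sh$. The operator $\partial_1^s$ only shifts and rescales coefficients, so the claim follows from Lemma 3.4. ∎

## 4. Monomial bases

Let $\Gamma$ be a lattice and $\bar A$ a $\Gamma$-graded domain. Assume that it has finitely many homogeneous generators whose degrees generate $\Gamma$ and lie in an open half-space. Inverting the nonzero homogeneous elements gives
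$$\mathcal K[\Gamma]=\bigoplus_{\gamma\in\Gamma}\mathcal K\sigma^\gamma.$$
Here $\mathcal K$ is the field of degree-zero fractions, and $\gamma\mapsto\sigma^\gamma$ is a multiplicative choice of homogeneous fractions. Put $c=\operatorname{trdeg}\mathcal K$. We encode an element $f$ of degree $\gamma$ by $f/\sigma^\gamma$ in a model of $\mathcal K$, and call the result its *model coordinates*.

We will often use the following observation. Take a Laurent monomial of degree zero, with exponents $O(b)$, in finitely many fixed homogeneous elements. Choosing a basis of the lattice of such monomials, we can write it as a Laurent monomial with exponents $O(b)$ in fixed elements of $\mathcal K$. Hence it has height $O(b)$. In particular, elements of $\bar A$ of degree $O(b)$ have height $O(b)$, and changing the choice of $\sigma^\gamma$ costs $\tilde O(b^c)$.

Theorem B is the case $M=A=\bar A$ of the following statement.

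**Theorem 4.1.** *Let $A\subset\bar A$ be a graded subalgebra over which $\bar A$ is finite, and let $M\subset\mathcal K[\Gamma]$ be a finitely generated graded $A$-module. Then $M$ has a basis that is a finite disjoint union of families*
$$\{g\,\theta_1^{a_1}\cdots\theta_l^{a_l}\mid a\in\mathbf N^l\},\qquad g\in M,\ \theta_i\in A\text{ homogeneous},\tag{4.1}$$
*such that, in every degree $\gamma=O(b)$, the conversions between basis coordinates and model coordinates cost $\tilde O(b^c)$ in both directions.*

*Proof.* In a linearly independent family (4.1), the $\theta_i$ are algebraically independent. Hence their Laurent monomials of degree zero form a lattice of rank at most $c$. The exponents occurring in degree $\gamma$ are $O(b)$ and lie in an affine subspace of dimension at most $c$. By Lemma 3.2, the conversion *to* model coordinates has the required cost for any basis of this form.

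We construct the basis and the opposite conversion by induction on $\dim A$. The case of dimension zero is trivial. We may replace $\bar A$ by its normalization, and multiply $M$ by a homogeneous element so that $M\subset\bar A$.

*The basis.* Choose a nonconstant homogeneous $h\in A$. Write its divisor as $\mathfrak p_0+\dots+\mathfrak p_{m-1}$, with repetitions, and extend this sequence periodically. These are homogeneous primes of height one in $\bar A$; let $\operatorname{val}_i$ be their valuations. Define the ideals
$$J_i=\{f\in\bar A\mid \operatorname{div}f\ge\mathfrak p_0+\dots+\mathfrak p_{i-1}\},\qquad J_0=\bar A.$$
Then $J_{i+m}=hJ_i$. Set
$$N_i=(M\cap J_i)/(M\cap J_{i+1}).$$
Divide by the appropriate power of a homogeneous uniformizer at $\mathfrak p_i$ and take the residue. Up to a shift of degree, this embeds $N_i$ in the graded ring of fractions of $\bar A/\mathfrak p_i$. It is a finitely generated module over $A/(A\cap\mathfrak p_i)$, so the induction hypothesis applies to it.

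By the Artin–Rees lemma, $M\cap J_{i+m}=h(M\cap J_i)$ for all large $i$. Choose the bases given by induction for finitely many $N_i$, and obtain the remaining ones by multiplying by powers of $h$. Lift their generators to $M\cap J_i$ and $A$. The filtration is finite in each degree, so this gives a basis of $M$ of the form (4.1).

*The valuations.* The field of degree-zero fractions of $\bar A/\mathfrak p_i$ is the residue field $\mathcal K_i$ of $\operatorname{val}_i|_{\mathcal K}$. There are two cases.

* If this restriction is trivial, then $\mathcal K_i=\mathcal K$. All nonzero elements of degree $\gamma$ have the same valuation, so $(J_{i+1})_\gamma$ is either $(J_i)_\gamma$ or zero.
* Otherwise $\operatorname{trdeg}\mathcal K_i\le c-1$. Since $\dim\bar A/\mathfrak p_i=c+\operatorname{rk}\Gamma-1$, equality holds, and the restriction is divisorial after rescaling.

In the second case, the image in $\mathcal K_i$ of an element $f\in(M\cap J_i)_\gamma$ is one coefficient of the expansion of $f/\sigma^\gamma$, multiplied by a known factor. That factor is the leading coefficient of a Laurent monomial in $h$, the uniformizer and the trivializing elements. It therefore has height $O(b)$.

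*The conversion.* Fix $\gamma=O(b)$ with $M_\gamma\neq0$, and let $i_0$ be the last index with $(J_{i_0})_\gamma\ne0$. Positivity of the grading gives $i_0=O(b)$. If $i<i_0$ and $(N_i)_\gamma\ne0$, we are in the second case.

For these indices, form a block matrix. Its $i$-th block of columns consists of the basis elements lifted from $(N_i)_\gamma$. Its $i$-th block of rows extracts the coefficient described above. This coefficient vanishes on $J_{i+1}$, so the matrix is lower triangular. By induction, its diagonal blocks have left inverses of cost $\tilde O(b^{c-1})$.

Consider $k$ consecutive indices starting at $i$. The corresponding basis elements lie in $J_i$. For each of the finitely many valuations, we need only the first $O(k)$ coefficients allowed in $J_i$. Within one family, the exponent of $h$ takes at most $k$ consecutive values. The exponent vectors lie in a translate of a fixed linear space, and fixing the exponent of $h$ leaves dimension at most $c-1$. They therefore satisfy (3.2) with $e=O(b)$. By Lemma 3.3, the submatrix costs $\tilde O(kb^{c-1})$.

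Now expand the input at the divisorial valuations by Lemma 3.3(1), and apply Lemma 2.1. This recovers all coordinates with $i<i_0$ at cost $\tilde O(b^c)$. Subtract their contribution using Lemma 3.2. The remainder lies in $(M\cap J_{i_0})_\gamma\cong(N_{i_0})_\gamma$. Compute its image in $\mathcal K_{i_0}$ and apply the induction hypothesis once more. In either of the two cases, this costs $\tilde O(b^c)$. ∎

## 5. Fourier transform

Until Section 5.5, let $K$ be compact, simply connected and semisimple, and let $K_0\subset K$ be a closed subgroup of codimension $n\geq1$. Denote their complexifications by $G$ and $H$. The group $H$ is reductive, and $G/H$ is affine.

Choose a Borel subgroup $B$ containing the complexification $T$ of a maximal torus of $K$, and call its roots negative. For dominant $\lambda$, the space
$$V_\lambda=\{v\in\mathbf C[G]\mid v(g\beta)=\lambda(\beta)^{-1}v(g),\ \beta\in B\}$$
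is the irreducible representation of highest weight $\lambda$ under left translation. The ring $R=\bigoplus V_\lambda$ is a finitely generated domain. We write $|\lambda|$ for the sum of the Dynkin labels and $\lambda^*$ for the highest weight of $V_\lambda^*$.

For a character $\chi$ of $H$, put
$$M_{\lambda,\chi}=\{\phi\in V_\lambda\mid h\phi=\chi(h)\phi,\ h\in H\}.$$
Let $\mathcal E_b^\chi$ be the span of the functions $g\mapsto\langle\alpha,g\phi\rangle$ with $\alpha\in V_\lambda^*$, $\phi\in M_{\lambda,\chi}$ and $|\lambda|\le b$. They are the sections of bandlimit $b$ of a homogeneous line bundle on $K/K_0$, and are functions on $K/K_0$ when $\chi=1$. The *Fourier coefficients* of $f\in\mathcal E_b^\chi$ are
$$\hat f(\lambda)=\dim V_\lambda\int_Kf(k)\,k^{-1}\,dk\ \in\ \operatorname{Hom}(V_\lambda,M_{\lambda,\chi}).\tag{5.1}$$
By Schur orthogonality, the only nonzero coefficient of $\langle\alpha,g\phi\rangle$ is $\alpha\otimes\phi$.

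Choose circle subgroups $c_1,\dots,c_n$ of $K$ whose tangent vectors form a basis of $\mathfrak k/\mathfrak k_0$, and set
$$\kappa(z)=c_1(z_1)\cdots c_n(z_n).$$
It extends to $(\mathbf C^\times)^n$ and gives a chart of $G/H$ in the variables $z_i-1$. For $f\in\mathcal E_b^\chi$, the function $f\circ\kappa$ determines $f$. It is a Laurent polynomial with exponents bounded in absolute value by $C_0b$, for a fixed integer $C_0$. The *samples* of $f$ are its values when each $z_i$ runs over the $(2C_0b+1)$-th roots of unity.

Put $m=2nC_0b+1$. Multiplication by $(z_1\cdots z_n)^{C_0b}$ turns $f\circ\kappa$ into a polynomial of degree less than $m$. Hence we can pass, at cost $\tilde O(b^n)$, between the samples, the Laurent coefficients, and the jet modulo $\mathfrak m^m$ at $z=1$.

**Theorem 5.1.** *There are bases of the spaces $V_\lambda$ and $M_{\lambda,\chi}$, independent of $b$, for which the following maps cost $\tilde O(b^n)$, uniformly in $\chi$:*

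1. *the map from the samples of $f\in\mathcal E_b^\chi$ to the matrices $\hat f(\lambda)$;*
2. *the map from these matrices to the samples;*
3. *the map from a linear form $\ell$ on sample vectors to the matrices $\hat f(\lambda)$ of the unique $f\in\mathcal E_b^\chi$ such that $\int_KfF=\ell(F)$ for all $F\in\mathcal E_b^{\chi^{-1}}$.*

Parts (1) and (3) are proved in Section 5.3, and part (2) in Section 5.4.

### 5.1. Residue functional

The algebra
$$A=\bigoplus_{\lambda,\chi}M_{\lambda,\chi}=R^{[H,H]}$$
is finitely generated; fix nonconstant homogeneous generators. Let $\Gamma$ be the group generated by their degrees $(\lambda,\chi)$. Let $\Gamma_0\subset\Gamma$ be the lattice of degrees with $\chi=1$, and let $r_0$ be its rank. Denote by $\mathcal K$ the field of degree-zero fractions of $A$, and by $c$ its transcendence degree.

Let $P\supset B$ be the largest parabolic subgroup to which all weights $\lambda$ occurring in $A$ extend. Put $Y=G/P$ and $N=\dim Y$. For these weights, $V_\lambda$ is the space of sections of a line bundle $L_\lambda$ on $Y$.

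The first lemma is a weak form of the local structure theorem [4]; we include the short proof.

**Lemma 5.2.** *We have $N+r_0+c\le n$.*

*Proof.* Ratios of homogeneous elements of $A$ with equal $\chi$ generate a field of transcendence degree $r_0+c$. They are rational functions on $H\backslash G$, invariant under the unipotent radical $U_P$ of $P$. So it suffices to find an orbit of $U_P$ of dimension $N$.

Let $\phi\in M_{\lambda,\chi}$ be the product of the generators of $A$, and choose $g$ with $\phi(g)\ne0$. Then $v=g^{-1}\phi$ has a nonzero highest weight component $v_\lambda$. Suppose that $0\ne\zeta\in\mathfrak u_P$ and $\operatorname{Ad}(g)\zeta\in\mathfrak h$. The element $\zeta$ is nilpotent and acts on $v$ by a scalar, so $\zeta v=0$. Let $\zeta_0$ be its component of highest degree in the principal grading. Taking highest components gives $\zeta_0v_\lambda=0$. This is impossible, since the stabilizer of $\mathbf Cv_\lambda$ is the parabolic subgroup opposite to $P$. ∎

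**Lemma 5.3.** *Every proper closed $H$-stable subset of $Y$ lies in the zero set of a nonzero homogeneous element of $A$. In particular, $\mathbf C(Y)^H=\mathcal K$.*

*Proof.* Its preimage in $G$ defines a proper closed $B$-stable subset of the affine variety $H\backslash G$. The ideal of that subset contains a $B$-eigenvector, which belongs to some $M_{\lambda,1}$. Applying this to the poles of an invariant rational function proves the second assertion. ∎

Choose a transcendence basis $t_1,\dots,t_c$ of $\mathcal K$, a basis $(\eta_j)$ over $\mathbf C(t)$, and its dual basis $(\eta_j^*)$ for the trace form. By Rosenlicht's theorem, a general $H$-orbit on $Y$ has codimension $c$. By Lemma 5.3, there is a homogeneous $q\in A$, divisible by all generators, such that on the affine open set $\Omega=\{q\ne0\}\subset Y$:

* the functions $t_i,\eta_j,\eta_j^*$ are regular and invertible;
* the differentials $dt_i$ are independent, and their common kernel is the tangent space of the $H$-orbit.

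The ring $\mathbf C[\Omega]^H=A[q^{-1}]_0$ is finitely generated. After inverting a suitable $p\in\mathbf C[t]$, we may also assume that it is the model $\bigoplus_j\eta_j\mathbf C[t,p^{-1}]$.

**Definition 5.4.** The *residue functional* is
$$I=\operatorname{CT}\circ\operatorname{Tr}_{\mathcal K/\mathbf C(t)}\circ\,\mathcal R\colon\ \mathbf C[\Omega]\to\mathbf C,$$
where $\mathcal R$ is the projection onto $H$-invariants and $\operatorname{CT}$ is the constant term in $\mathbf C((t_1))\cdots((t_c))$.

**Proposition 5.5.** *For every regular vector field $\xi$ on $\Omega$, there is $d_\xi\in\mathbf C[\Omega]$ such that*
$$I(\xi F)=-I(d_\xi F),\qquad F\in\mathbf C[\Omega].$$

*Proof.* Since $\Omega$ is affine, there are vector fields $\vartheta_i$ with $\vartheta_it_j=\delta_{ij}t_j$. Averaging makes them $H$-invariant. They then commute with $\mathcal R$ and induce on $\mathcal K$ the derivations extending $t_i\partial/\partial t_i$. These derivations commute with the trace, so $I\circ\vartheta_i=0$. We also have $I\circ\zeta=0$ for $\zeta\in\mathfrak h$.

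Together, these vector fields span every tangent space. Thus $\xi=\sum a_k\zeta_k$ with $a_k\in\mathbf C[\Omega]$ and $I\circ\zeta_k=0$. The function $d_\xi=\sum\zeta_ka_k$ has the required property. ∎

**Example 5.6.** For the two-sphere, we have $Y=\mathbf P^1$, $r_0=1$ and $c=0$, and we may take $\Omega=\mathbf C^\times$ with coordinate $y$. The fixed vector in $V_{2l}$ is $y^l$, and $I$ is the constant term in $y$. For $\xi=\partial_y$, we get $d_\xi=-1/y$.

We now choose the bases. Divide sections of $L_\lambda$ by the highest vector $v_\lambda$. This identifies $V_\lambda$ with a space of polynomials $v(y)$ of degree $O(|\lambda|)$ on the open cell $\mathbf A^N\subset Y$. Apply Theorem 4.1 to the sum of the $V_\lambda$ over the dominant characters of $P$. It gives bases, depending only on $P$, in which conversion to and from polynomials costs $\tilde O(b^N)$.

For the spaces $M_{\lambda,\chi}$, apply Theorem 4.1 to $A$. If $\Gamma$ has torsion, first choose a sublattice of finite index. Then apply the theorem to each of its cosets, viewing the corresponding part of $A$ as a module over the subalgebra graded by the sublattice.

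Choose Laurent monomials $\sigma_1,\dots,\sigma_{r_0}$ in the generators of $A$ whose degrees form a basis of $\Gamma_0$. Assuming $\mathcal E_b^\chi\ne0$, choose a monomial $\sigma_0$ in these generators of degree $(\lambda_0,\chi)$ with $|\lambda_0|\le b$. Every weight $\lambda$ relevant to $\mathcal E_b^\chi$ is the weight of $\sigma_0\sigma^{l'}$ for a unique $l'\in\mathbf Z^{r_0}$, and $l'=O(b)$. Choose a common bound $e=O(b)$ for the heights in $M_{\lambda,\chi}/(\sigma_0\sigma^{l'})$.

For $l=(l',l'')$, where $l''\in\mathbf N^c$ and $|l''|\le e(1+\deg p)$, set
$$\phi_{j,l}=\sigma_0\sigma^{l'}p^{-e}\eta_jt^{l''},\qquad
\psi_{j,l}=(\sigma_0\sigma^{l'})^{-1}p^{e}\eta_j^*t^{-l''}.\tag{5.2}$$
These are nowhere vanishing sections of $L_\lambda$ and $L_\lambda^{-1}$ on $\Omega$. They are $H$-eigenvectors with characters $\chi$ and $\chi^{-1}$. By the definition of $I$,
$$\phi=\sum_{j,l''}I(\psi_{j,l}\,\phi)\,\phi_{j,l},\qquad\phi\in M_{\lambda,\chi}.\tag{5.3}$$
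The coefficients in (5.3) are the model coordinates of $\phi$.

The matrices $\hat f(\lambda)$ have $O(b^{r_0+N})$ columns in total. By Theorem 4.1 and Lemma 5.2, we can therefore pass at cost $\tilde O(b^n)$, in both directions, between these matrices and the covectors
$$\alpha_{j,l}\in V_\lambda^*,\qquad\alpha_{j,l}(v)=I\big(\psi_{j,l}\,\hat f(\lambda)v\big).\tag{5.4}$$
It remains to relate these covectors to the samples.

### 5.2. Dyadic monomials

Choose nilpotent elements $\xi_1,\dots,\xi_n\in\mathfrak g$ that give a basis of $\mathfrak g/\mathfrak h$. Write $a\in\mathbf N^n$ in binary as $a=\sum_k2^k\epsilon^{(k)}$, where $\epsilon^{(k)}\in\{0,1\}^n$, and define the word
$$\xi^{[a]}=w_0w_1w_2\cdots,\qquad w_k=\xi_1^{2^k\epsilon_1^{(k)}}\cdots\xi_n^{2^k\epsilon_n^{(k)}}.$$
Its length is $|a|$. For every dyadic cube $Q$,
$$\xi^{[a]}=\xi^{[a-a_Q]}\,\xi^{[a_Q]},\qquad a\in Q.\tag{5.5}$$

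The $\xi_i$ act on formal sections of any homogeneous line bundle at the base point of $G/H$. In the trivialization given by $\kappa$, each acts as its vector field plus a known series.

**Lemma 5.7.** *The map*
$$\Theta\colon\ F\bmod\mathfrak m^m\longmapsto\big((\xi^{[a]}F)(1)\big)_{|a|<m}$$
*is invertible, and $\Theta^{-1}$ costs $\tilde O(b^n)$, uniformly in the line bundle.*

*Proof.* The map is block triangular by degree. On $\mathfrak m^d/\mathfrak m^{d+1}$, it takes the partial derivatives of order $d$ along the tangent vectors of the $\xi_i$. This diagonal block is inverted by a rescaling and a linear substitution, at cost $\tilde O(b^{n-1})$.

Now take $F\in\mathfrak m^d/\mathfrak m^{d+k}$ and the outputs with $d\le|a|<d+k$. For a dyadic cube $Q$ of side $s$ meeting this set of indices, consider $\xi^{[a_Q]}F$. It has order at least $d-|a_Q|$, and we retain its terms of degree less than
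$$\min(d+k-|a_Q|,\ ns).$$
This is a window of width $O(\min(k,s))$ in degrees $O(s)$.

By (5.5), we pass to a child by applying at most $n$ of the operators $\xi_i^{s/2}$. They lose $|a_{Q'}|-|a_Q|\le ns/2$ orders of precision, so the retained terms suffice. By Lemma 3.5, the cost is $\tilde O(\min(k,s)s^{n-1})$. There are $O((1+k/s)(b/s)^{n-1})$ cubes of side $s$, and the cubes of side one give the outputs. Thus this submatrix costs $\tilde O(kb^{n-1})$, and Lemma 2.1 applies. ∎

None of the $\xi_i$ vanishes identically on $Y$. Otherwise it would lie in an ideal of $\mathfrak g$ contained in $\mathfrak p$. It would then act trivially on all relevant $V_\lambda$, hence on $\mathbf C[G/H]$, contrary to $\xi_i\notin\mathfrak h$. We translate the coordinates $y$ so that the origin lies in $\Omega$ and no $\xi_i$ vanishes there.

Fix a finite-dimensional subspace $W\subset\mathbf C[\Omega]$ and a common denominator $\Delta(y)$ for it with $\Delta(0)\ne0$. Given known affine maps $w_i\colon\mathbf C^{r_0+c}\to W$, put
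$$D_i(l)=-\xi_i-w_i(l).$$
If $\xi^{[a]}=\xi_{i_1}\cdots\xi_{i_k}$, write $D_a(l)=D_{i_k}(l)\cdots D_{i_1}(l)$. Let $L$ be the least power of two with $L\ge m$.

**Proposition 5.8.** *For any array $(x_a)_{|a|<m}$, the function*
$$P_l(y)=\Delta^{nL}\sum_ax_aD_a(l)\,1$$
*is a polynomial of degree $O(b)$. Computing these polynomials for all $l$ in a known integer box of side $O(b)$ costs $\tilde O(b^n)$, uniformly in the maps $w_i$.*

*Proof.* For a dyadic cube $Q$ of side $s\le L$, set
$$P_Q(l,y)=\Delta^{ns}\sum_{a\in Q}x_aD_{a-a_Q}(l)\,1.$$
The vector fields $\xi_i$ have polynomial coefficients. Each $D_i(l)$ adds at most one factor $\Delta$ to the denominator, and raises the degree of the numerator by at most one in $l$ and by a bounded amount in $y$. Thus $P_Q$ is a polynomial of degree $O(s)$ in $r_0+c+N$ variables.

By (5.5),
$$P_Q=\Delta^{ns}\sum_{Q'\text{ child of }Q}D_{a_{Q'}-a_Q}(l)\big(\Delta^{-ns/2}P_{Q'}\big).$$
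Each operator in this sum is a product of at most $n$ powers $D_i(l)^{s/2}$.

Evaluate the $P_{Q'}$ on a product grid of $O(s^{r_0+c})$ values of $l$, large enough to interpolate $P_Q$. For each value, compute the right-hand side as a power series in $y$ to order $O(s)$. By Lemma 3.5, this costs $\tilde O(s^N)$, and it determines the polynomial in $y$. Finally, interpolate in $l$.

By Lemma 5.2, one cube costs $\tilde O(s^n)$, and there are $(L/s)^n$ cubes of side $s$. It remains to evaluate the polynomial of the largest cube on the prescribed box, which also costs $\tilde O(b^n)$. ∎

For fixed $j$, the logarithmic derivatives $(\xi_i\phi_{j,l})/\phi_{j,l}$ and $(\xi_i\psi_{j,l})/\psi_{j,l}$ are affine in $l$ by (5.2). They lie in the span of the logarithmic derivatives of the generators of $A$ and of $p,t_k,\eta_j,\eta_j^*$. We take for $W$ the sum of these spans and the lines $\mathbf Cd_{\xi_i}$. It is independent of $b$ and $\chi$.

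### 5.3. Fourier transform: analysis

We first prove part (3) of Theorem 5.1. By transposition, we can convert $\ell$ into a linear form on jets and then apply the transpose of $\Theta^{-1}$. At cost $\tilde O(b^n)$, this gives $u=\sum_ax_a\xi^{[a]}$ such that
$$\int_KfF=\ell(F)=(uF)(1),\qquad F\in\mathcal E_b^{\chi^{-1}}.$$

For $v\in V_\lambda$, the function $F_v(g)=I(\psi_{j,l}\,g^{-1}v)$ belongs to $\mathcal E_b^{\chi^{-1}}$, and the map $v\mapsto F_v$ is $G$-equivariant. By (5.1) and (5.4),
$$\alpha_{j,l}(v)=\dim V_\lambda\cdot I(\psi_{j,l}\,uv).\tag{5.6}$$

Write $\psi=\psi_{j,l}$ and take $w_i(l)=(\xi_i\psi)/\psi+d_{\xi_i}$. For $E\in\mathbf C[\Omega]$, Proposition 5.5 applied to $E\psi v$ gives
$$I(E\psi\,\xi_iv)=I\big((D_i(l)E)\,\psi v\big).$$
Moving the letters of $u$ one at a time, we obtain
$$I(\psi\,uv)=I\big(\Delta^{-nL}P_l\,\psi v\big).$$
There are finitely many indices $j$, so Proposition 5.8 computes all these polynomials at cost $\tilde O(b^n)$.

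Choose a linear form $\mathcal L_{j,l}$ on $\mathbf C[y]$ such that
$$\mathcal L_{j,l}(E)=I(\Delta^{-nL}\psi_{j,l}v_\lambda E)$$
whenever the argument of $I$ is regular on $\Omega$. This form is known, and (5.6) becomes
$$\alpha_{j,l}(v)=\dim V_\lambda\cdot\mathcal L_{j,l}\big(P_l(y)\,v(y)\big).$$
Apply the Hankel map (2.1) to $P_l$, and then the transpose of the map from basis coordinates in $V_\lambda$ to polynomials. This computes $\alpha_{j,l}$ at cost $\tilde O(b^N)$. There are $O(b^{r_0+c})$ pairs $(j,l)$, so part (3) follows from Lemma 5.2.

For part (1), note that $fF\in\mathbf C[G/H]$, and that $\kappa$ embeds this ring in the Laurent polynomials. Extend the invariant integral to a linear form on all Laurent polynomials. Its Hankel map converts the Laurent coefficients of $f$ into a linear form restricting to $F\mapsto\int_KfF$. This costs $\tilde O(b^n)$, and part (3) finishes the proof. ∎

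### 5.4. Fourier transform: synthesis

We now prove part (2). For a word $u=\xi_{i_1}\cdots\xi_{i_k}$, put $\check u=(-\xi_{i_k})\cdots(-\xi_{i_1})$. If $f(g)=\langle\alpha,g\phi\rangle$, then
$$(uf)(1)=\langle\alpha,\check u\phi\rangle.$$

The individual sections $\phi_{j,l}$ need not belong to $V_\lambda$, so we extend this pairing. Define a linear map $\rho_\lambda$ from germs of sections of $L_\lambda$ at $y=0$ to $V_\lambda$ as follows. Take the jet of a sufficiently large order $O(b)$, and apply the circuit converting polynomials to basis coordinates. This map is the identity on $V_\lambda$ and costs $\tilde O(b^N)$.

By (5.3), we have $\hat f(\lambda)=\sum_{j,l''}\alpha_{j,l}\otimes\phi_{j,l}$. Take $w_i(l)=(\xi_i\phi_{j,l})/\phi_{j,l}$, so that $-\xi_i(E\phi_{j,l})=(D_i(l)E)\phi_{j,l}$. By bilinearity,
$$\sum_ax_a(\xi^{[a]}f)(1)=\sum_{j,l}\big\langle\alpha_{j,l},\ \rho_\lambda(\Delta^{-nL}P_l\,\phi_{j,l})\big\rangle,\tag{5.7}$$
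where the polynomials $P_l$ are formed separately for each $j$.

By Proposition 5.8 and multiplication by known series, the map
$$(x_a)\longmapsto\big(\rho_\lambda(\Delta^{-nL}P_l\,\phi_{j,l})\big)_{j,l}$$
costs $\tilde O(b^n)$. By (5.7), its transpose sends the covectors $\alpha_{j,l}$ to $\Theta(f)$. Lemma 5.7 recovers the jet of $f$, and hence its samples. This completes the proof of Theorem 5.1. ∎

### 5.5. Fourier transform: other groups and grids

*Proof of Theorem A.* After passing to a finite cover, write $K=K'\times Z$, where $K'$ is simply connected and semisimple and $Z$ is a torus. Dividing by $Z\cap K_0$, we may assume that $K_0$ is the graph of a homomorphism $\zeta\colon K_0'\to Z$, where $K_0'\subset K'$. Then $n=n'+\dim Z$, with $n'=\dim K'/K_0'$.

Sample on the product of the grid in $K'$ and an equispaced grid in $Z$. The abelian fast Fourier transform gives $f(k,z)=\sum_af_a(k)z^a$, with $O(b^{\dim Z})$ terms. Each $f_a$ is a section of bandlimit $b$ of the line bundle with character $\zeta^{-a}$. Since Theorem 5.1 is uniform in the character, each term costs $\tilde O(b^{n'})$ in either direction; the case $n'=0$ is trivial. ∎

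**Remark 5.9.** One can replace $\kappa$ by any product of $n$ circle subgroups whose map to $K/K_0$ is submersive somewhere, such as a parametrization by Euler angles. Indeed, after complexification both maps give charts at a general point of $G/H$. Lemma 3.4 converts between the two Laurent polynomials at cost $\tilde O(b^n)$.

## 6. Application: Clebsch–Gordan transform

In this section, $Y=G/B$, so $N$ is the number of positive roots. Let $r$ be the rank of $G$. Every $V_\lambda$ carries the basis chosen in Section 5.1 for $P=B$, and $V_\lambda^*$ carries the dual basis.

### 6.1. Invariant pairings

The Fourier transform produces coordinates in the dual bases. To return to the original ones, we apply Theorem 5.1 to a symmetric space.

**Proposition 6.1.** *There are isomorphisms of $G$-modules $V_\lambda^*\to V_{\lambda^*}$ whose direct sum over $|\lambda|\le b$, as well as its inverse, costs $\tilde O(b^{N+r})$.*

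*Proof.* Let $H$ be the fixed subgroup of a Chevalley involution preserving $K$. Then $\dim G/H=N+r$. By the Cartan–Helgason theorem [9, Chapter V, Theorem 4.1], $V_\lambda^H$ is one-dimensional if all Dynkin labels of $\lambda$ are even, and zero otherwise. In particular, $P=B$, and the Fourier coefficients identify $\mathcal E_b^1$ with the sum of the $V_\lambda^*$ over even $\lambda$ with $|\lambda|\le b$.

Let $\mathsf A$, $\mathsf S$ and $\mathsf C$ be the matrices of the circuits in parts (1), (2) and (3) of Theorem 5.1. Let $\mathsf W$ be the bilinear form on sample vectors extending $\int_KfF$, constructed in Section 5.3. All four cost $\tilde O(b^{N+r})$.

The matrix $\mathsf S^t\mathsf W\mathsf S$ represents the invariant form on $\mathcal E_b^1$. It pairs $V_\lambda^*$ nondegenerately with $V_{\lambda^*}^*$, and so gives the required isomorphisms for even $\lambda$. Its inverse is $\mathsf C\mathsf A^t$. Indeed, $\mathsf A^t$ extends a linear form on $\mathcal E_b^1$ to sample vectors, and $\mathsf C$ finds the element representing it.

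Now fix a weight $\epsilon$ with labels in $\{0,1\}$, and consider the weights $\lambda\equiv\epsilon$ modulo two. Let $\omega_\lambda\in V_\lambda\otimes V_{\lambda^*}$ be a nonzero invariant tensor, and write $\omega_\epsilon=\sum_ie_i\otimes e_i'$. Since $R\otimes R$ is a domain, $\omega_{\lambda-\epsilon}\,\omega_\epsilon$ is a nonzero multiple of $\omega_\lambda$. This reduces the map $V_\lambda^*\to V_{\lambda^*}$ to a fixed number of applications of the even case, together with multiplications by $e_i$, $e_i'$ and their transposes.

For the inverse, let $\beta_{\lambda+\epsilon}$ be the invariant pairing of $V_{\lambda+\epsilon}$ with $V_{(\lambda+\epsilon)^*}$ obtained above. The form
$$(v,v')\longmapsto\sum_i\beta_{\lambda+\epsilon}(e_iv,e_i'v')$$
is invariant. It is nonzero, since its value on $\omega_\lambda$ is $\beta_{\lambda+\epsilon}(\omega_\epsilon\omega_\lambda)\ne0$. So it gives the inverse up to a known scalar.

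Each multiplication costs $\tilde O(b^N)$ in the polynomial model, and there are $O(b^r)$ weights. Summing over the finitely many $\epsilon$ proves the claim. ∎

### 6.2. Tensor products

Put $C_{\lambda\mu\nu}=(V_\lambda\otimes V_\mu\otimes V_\nu)^G$. The algebra
$$\mathcal C=\bigoplus_{\lambda,\mu,\nu}C_{\lambda\mu\nu}=(R^{\otimes3})^G$$
is a finitely generated domain. We give it the basis of Theorem 4.1.

**Theorem 6.2.** *For $|\lambda|,|\mu|\le b$, there is an isomorphism of $G$-modules*
$$V_\lambda\otimes V_\mu\xrightarrow{\ \sim\ }\bigoplus_\nu V_{\nu^*}\otimes C_{\lambda\mu\nu}$$
*such that both it and its inverse cost $\tilde O(b^{2N})$.*

*Proof.* Let $\dot w_0$ represent the longest element of the Weyl group. The pair $(B,\dot w_0B)$ has an open orbit in $Y\times Y$, with stabilizer $T$. Hence
$$v\otimes v'\longmapsto f,\qquad f(g)=v(g)\,v'(g\dot w_0),\tag{6.1}$$
is an equivariant embedding into $\mathcal E_{b'}^\chi$ for $H=T$, where $\chi=-(\lambda+w_0\mu)$ and $b'=O(b)$. Here $n=2N$ and $P=B$. We proceed in four steps, each of which costs $\tilde O(b^{2N})$ in both directions.

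*Step 1: from tensors to samples.* Convert the tensor into a polynomial on the product of the two open cells, one factor at a time. At a general point $z_0$, the map $z\mapsto(\kappa(z)B,\kappa(z)\dot w_0B)$ is étale, and its value lies in this product. The germ of $f\circ\kappa$ at $z_0$ is obtained from the polynomial by a fixed change of chart and multiplication by a known invertible series. Both the polynomial and the Laurent polynomial $f\circ\kappa$ are recovered from jets of order $O(b)$. So Lemma 3.4 gives the bound.

*Step 2: the Fourier transform.* Apply Theorem 5.1 to $f$.

*Step 3: the multiplicity spaces.* Contraction identifies $V_\lambda\otimes V_\mu$ with $\bigoplus_\nu V_\nu^*\otimes C_{\lambda\mu\nu}$. View $\Phi\in C_{\lambda\mu\nu}$ as a function on $G^3$, and put $\phi=\Phi(1,\dot w_0,\cdot)\in M_{\nu,\chi}$. Invariance gives $\Phi(g,g\dot w_0,\cdot)=g\phi$. Therefore (6.1), followed by the Fourier transform, sends $\alpha\otimes\Phi$ to $\alpha\otimes\phi$. We need to convert between the coordinates of $\phi$ and of $\Phi$.

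The field of degree-zero fractions of $\mathcal C$ is $\mathbf C(Y^3)^G$. Indeed, the polar divisor of an invariant function is $G$-stable, and it is defined by an invariant section because $G$ has no nontrivial characters. Restriction to the fiber over $(B,\dot w_0B)$ identifies this field with $\mathbf C(Y)^T$, which has transcendence degree $N-r$. By Lemma 5.3, this is also the field used for the spaces $M_{\nu,\chi}$.

The map $\Phi\mapsto\phi$ is multiplicative and injective on each graded component. So the elements of this field encoding $\Phi$ and $\phi$ differ by a known Laurent monomial of degree zero, with exponents $O(b)$, in fixed homogeneous elements. By Theorem 4.1, the conversion costs $\tilde O(b^{N-r})$ in both directions. It is applied to $O(b^{N+r})$ columns.

*Step 4: the dual bases.* We have now reached $\bigoplus_\nu V_\nu^*\otimes C_{\lambda\mu\nu}$. The height bound gives $\dim C_{\lambda\mu\nu}=O(b^{N-r})$. Thus $O(b^{N-r})$ applications of Proposition 6.1 convert all copies of $V_\nu^*$ to $V_{\nu^*}$. ∎

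This proves Theorem C. Since the input and the output use the same bases, the transform can be iterated.

**Corollary 6.3.** *For fixed $k\ge2$ and $|\lambda_i|\le b$, a decomposition of $V_{\lambda_1}\otimes\dots\otimes V_{\lambda_k}$ into irreducible representations, and its inverse, cost $\tilde O(b^{kN})$.*

*Proof.* Each application of Theorem 6.2 produces $O(b^r\cdot b^{N-r})=O(b^N)$ summands, with highest weights of size $O(b)$. Hence the first $j$ factors split into $O(b^{(j-1)N})$ summands. Apply the theorem to each summand and the next factor, for each of the $O(b^{(k-j-1)N})$ basis vectors of the remaining factors. This stage costs $\tilde O(b^{kN})$, and there are $k-1$ stages. ∎
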